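\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\mA}{\mathsf{A}}
\newcommand{\mB}{\mathsf{B}}
\newcommand{\mL}{\mathsf{L}}
\newcommand{\mR}{\mathsf{R}}
\newcommand{\QMA}{\mathsf{QMA}}
\newcommand{\PSPACE}{\mathsf{PSPACE}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\viol}{viol}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\nxt}{next}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dvg}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
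\newtheorem{fact}[theorem]{Fact}

\title{A Quantum PCP Theorem with Combinatorial Soundness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that it is $\PSPACE$-hard, and hence $\QMA$-hard, to distinguish a frustration-free Hamiltonian of constant locality from one in which every nonzero state violates an inverse-polylogarithmic fraction of the terms. This is a quantum PCP theorem with polylogarithmic query complexity and combinatorial soundness. It is a quantum counterpart of the PCPs that Anshu, Breuckmann, Golowich, Nguyen, and Vazirani (FOCS'26) obtained from classical fault-tolerance. The theorem does not give an energy gap. In fact, it implies that no efficient transformation turns combinatorial soundness into even an inverse-polynomial energy gap, unless $\QMA=\PSPACE$.
\end{abstract}

\tableofcontents

\section{Introduction}
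The quantum PCP conjecture~\cite{AN02,AAV13} asks whether quantum constraint systems stay hard when their frustration is spread over a large fraction of the constraints, as classical ones do~\cite{AS98,ALMSS98}. Anshu, Breuckmann, and Nguyen~\cite{ABN24} proposed to reach it through fault-tolerance against adversarial errors. Anshu, Breuckmann, Golowich, Nguyen, and Vazirani~\cite{ABGNV26} carried out this plan for classical circuits, where it yields PCPs with polylogarithmically many queries. A quantum fault-tolerance scheme followed in~\cite{BGV26}.

The soundness that these methods handle best is \emph{combinatorial}~\cite{ABN24,BNZ26}. It counts the constraints that a state fails to satisfy exactly, instead of adding up their energies. To our knowledge, no quantum PCP with subpolynomially many queries was known even in this sense. We construct one with polylogarithmically many. The construction captures all of $\PSPACE$, so it also sets a limit on what combinatorial soundness can imply.

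We define the problem in Section~\ref{sec:back} and state the result in Section~\ref{sec:result}. Section~\ref{sec:outline} outlines the proof, and Section~\ref{sec:prior} discusses earlier work.

\subsection{Background on Quantum Satisfiability}\label{sec:back}
An instance $\cP$ of quantum $k$-SAT~\cite{Bra06} is a list of $|\cP|$ projectors, called \emph{terms}, each acting on at most $k$ qubits. A state $\Psi$ \emph{satisfies} a term $P$ if $P\Psi=0$, and \emph{violates} it otherwise. Let
\[
\viol(\cP)=\min_{\Psi\neq0}\ \#\{P\in\cP:P\Psi\neq0\}.
\]
The instance is \emph{satisfiable}, or frustration-free, if $\viol(\cP)=0$. In general $\viol(\cP)$ is the least number of terms whose deletion makes $\cP$ satisfiable. It equals the ground energy of $\sum_{P\in\cP}P$ when the terms are diagonal, and in general it is an upper bound on that energy.

\subsection{Main Result on Quantum PCPs}\label{sec:result}
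\begin{theorem}[Informal statement of Theorem~\ref{thm:main}]\label{thm:inf}
There are constants $k,C$ for which it is $\PSPACE$-hard to distinguish the following cases for a quantum $k$-SAT instance $\cP$:
\begin{enumerate}
\item (Completeness) $\cP$ is satisfiable.
\item (Soundness) Every nonzero state violates at least a $1/(\log|\cP|)^{C}$ fraction of the terms.
\end{enumerate}
\end{theorem}

Grouping the terms into the neighborhoods of an expander gives terms on polylogarithmically many qubits, of which no nonzero state satisfies more than half in the second case. Disjoint copies of an arbitrary instance give only a gap of $|\cP|^{-\epsilon}$.

The local Hamiltonian problem with an inverse-polynomial promise gap lies in $\QMA$~\cite{KSV02}. Theorem~\ref{thm:inf} therefore has the following consequence.

\begin{corollary}\label{cor:barrier}
Unless $\QMA=\PSPACE$, no polynomial-time algorithm maps quantum $k$-SAT instances to local Hamiltonian instances with an inverse-polynomial promise gap so that the two cases of Theorem~\ref{thm:inf} go to low and high ground energy, respectively.
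\end{corollary}

Theorem~\ref{thm:inf} falls short of the quantum PCP conjecture in two ways. Its gap is inverse-polylogarithmic, as in~\cite{ABGNV26}, and we leave a constant gap open. More importantly, it counts violated terms and does not bound the energy. Corollary~\ref{cor:barrier} indicates that no general transformation closes this second difference, although it does not rule out an energy analysis of a particular construction.

\subsection{Construction via Reversible Fault-Tolerance}\label{sec:outline}
Each of our terms says that certain pairs of amplitudes are equal up to a sign. An instance is thus a signed graph on basis strings, whose edges are reversible local moves. It is satisfiable when some component has no cycle of negative sign. For soundness we must find such a cycle after an adversary has disabled some moves and has also chosen the string we start from.

We build a machine whose moves simulate a polynomial-space computation on two encoded registers. One register holds the current step while the other is rewritten, and a PCP of proximity ties them together at each handover. The machine keeps running around disabled moves because it permits a small amount of noise. This raises three problems.

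\paragraph{Rejecting.} Noise can imitate a rejecting state locally, so we cannot simply forbid a local pattern. Instead the machine carries a syndrome, which we call the \emph{flux}, and the moves that change it have signs. Adding a whole codeword returns the flux to its starting value and can produce the sign $-1$. On the way the flux becomes large, which is permitted only after the computation has rejected. The codeword can be chosen to avoid any small set of disabled moves.

\paragraph{Escaping the noise limit.} The adversary can start the machine with exactly as much noise as is permitted. We need such a configuration to have many moves that lower the noise immediately. Our codes and our PCP therefore have greedy local decoders, and we combine them into a cost function with no local minimum near the limit.

\paragraph{Enforcing the limit locally.} The bound on the cost is one global inequality. We certify it by a flow that carries unused budget to the places that need it. Capacities must be bounded, since otherwise one fault could drain the whole budget. The adversary could then block the network with circulations, so we charge a quadratic toll on each edge. The toll makes saturated edges rare, and local moves can remove circulations and recover their tolls.

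\subsection{Comparison to Prior Work}\label{sec:prior}
The circuit-to-Hamiltonian map of~\cite{ABN24} loses a polynomial in the depth for combinatorial soundness, but an exponential for energy. Bafna, Nguyen, and Zhang~\cite{BNZ26} use this map to give a locality-preserving gap amplification step with combinatorial soundness. The same notion appears in the combinatorial NLTS theorem~\cite{AB22}, which concerns circuit depth rather than hardness. With exponentially small gaps, the local Hamiltonian problem is $\PSPACE$-complete~\cite{FL18}. Aharonov and Grilo~\cite{AG19} used the picture of moves on basis strings to show that uniform stoquastic instances with a constant energy gap are in $\mathsf{NP}$. Our proof uses no quantum fault-tolerance, and its only non-stoquastic ingredient is the sign on the flux moves.

Rewriting one encoded register at a time follows the hardness of approximate reconfiguration due to Hirahara and Ohsaka~\cite{HO24} and to Karthik and Manurangsi~\cite{KM23}. There the starting point is given and every move is available, so the three problems above do not arise.

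Our codes live on cubical complexes, as in~\cite{DELLM22,PK22,DLV24}. Their analysis combines local minimality with the agreement property of threefold tensor codes~\cite{BS06,Vid15}, a combination also used by Gay and Jeronimo~\cite{GJ26}. Restricting polynomials to an expanding complex is in the spirit of~\cite{DLZ23,KT26}. The arithmetization follows~\cite{PS94,BS08}, and the locality reduction uses Kitaev's unary clock~\cite{KSV02}.

\section{Preliminaries}
\subsection{Signed Instances}
\begin{definition}
A \emph{signed term} on a set $S$ of qubits is a set of triples $(x,x',\pm)$ with $x,x'\in\{0,1\}^S$. A state $\Psi$ satisfies it if $\Psi(x,y)=\pm\Psi(x',y)$ for each of these triples and every assignment $y$ to the other qubits. A \emph{signed instance} is a list of signed terms. It has \emph{complexity} $t$ if each term acts on at most $t$ qubits, each qubit lies in at most $t$ terms, and each term is recognized by a given circuit of size at most $t$.
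\end{definition}

The projector of a signed term is the one onto the span of the vectors $|x\rangle\mp|x'\rangle$. The triple $(x,x,-)$ forbids the pattern $x$, and a term made of such triples is called a \emph{check}.

\subsection{Expanders and Routing}
We write $\Tr$ for the trace to $\bF_2$.

\begin{fact}[Weil bound; {\cite[Theorem 5.38]{LN97}}]\label{fact:weil}
If $P\in\bF_{2^e}[t]$ has odd degree $r$, then $|\sum_t(-1)^{\Tr P(t)}|\le(r-1)2^{e/2}$.
\end{fact}

A Cayley graph on $V=\bF_2^\mu$ has \emph{bias} $\lambda$ if every nontrivial character has average at most $\lambda$ in absolute value over the generators. For $2\le e\le\mu$, the vectors $(t,\Tr t^3,\Tr t^5,\dots)\in\bF_{2^e}\times\bF_2^{\mu-e}$ with $t\ne0$ are distinct and nonzero. By Fact~\ref{fact:weil} they give a simple graph of degree $D=2^e-1$ and bias $6\mu2^{-e/2}$. By an \emph{expander} we mean such a graph.

Let $\deg_S(u)$ be the number of neighbors of $u$ in $S$. If $S,S'\subseteq V$ have densities $p,p'$, then Parseval's identity gives
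\begin{equation}\label{eq:mix}
\frac1{|V|}\sum_{u\in V}\Big(\frac{\deg_S(u)}D-p\Big)^2\le\lambda^2,
\qquad
\Big|\frac1{D|V|}\sum_{u\in S'}\deg_S(u)-pp'\Big|\le\lambda.
\end{equation}

\begin{fact}[Bene\v{s} routing~\cite{Ben65}]\label{fact:benes}
Every permutation of $\bF_2^\mu$ is a product of $2\mu-1$ layers, each of which swaps some of the pairs $\{h,h+e_j\}$ for a single basis vector $e_j$. The layers can be found in time $\poly(2^\mu)$.
\end{fact}

\subsection{A Hard Problem}
\begin{lemma}\label{lem:hard}
Given a circuit $\nxt:\{0,1\}^n\to\{0,1\}^n$ with $\nxt(0^n)=0^n$, it is $\PSPACE$-hard to decide whether some string never reaches $0^n$ under iteration.
\end{lemma}
\begin{proof}
Fix a polynomial-space decider and an input. Let nonzero strings encode a state of the decider and a counter whose range exceeds its running time. Send rejecting states to $0^n$. Send accepting states, malformed strings, and all remaining strings with a full counter to the initial state with counter zero. Otherwise take one step and increment the counter. If the input is accepted, the initial string lies on a cycle avoiding $0^n$. If not, every string reaches $0^n$.
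\end{proof}

We fix such a circuit from now on. A \emph{component} means a connected component of the graph with edges $\{x,\nxt(x)\}$. The component of $0^n$ consists exactly of the strings that reach $0^n$. Let $m$ be least such that $2^m$ is at least $n$ and at least the size of the circuit. By padding, we assume $m$ exceeds a large absolute constant. Every $\poly(m)$ below is bounded by an absolute polynomial.

\section{Gadgets from Box Codes}
This section constructs codes with greedy decoders. It then gives a gadget that produces the sign and a gadget that verifies one step of $\nxt$.

\subsection{Box Codes}
Let $\ell=2^e$ be the least power of two with $\ell\ge10^4m^2$. Put $q=\ell^2$, $\bF=\bF_q$, and $\bar t=t^\ell$. For $m\le r\le2m$, define $g:\bF\to\bF^r$ and $\sigma:\bF\to\bF_2^r$ by
\[
g_j(t)=\sum_{i=0}^{e-1}t^{(2j-1)2^i},\qquad
\sigma(t)=g(t)+g(\bar t)=(\Tr t^{2j-1})_{j=1}^r .
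\]
The complex $X_r$ has one \emph{box} for each $(h,\omega)\in\bF_2^r\times\bF_2^3$. A box is a copy of $\bF^3$ with coordinates $t_1,t_2,t_3$. We glue the \emph{plane} $t_i=t$ of the box $(h,\omega)$ to the plane $t_i=\bar t$ of the box $(h+\sigma(t),\omega+e_i)$, preserving the other two coordinates. Since $\sigma(\bar t)=\sigma(t)$, the planes are the edges of a $3q$-regular multigraph on the boxes. Gluings in different directions commute, so each axis-parallel \emph{line} lies in four boxes and four planes, which form a $4$-cycle.

Fix a degree bound $d\le q/2$. Unless stated otherwise, $d=q/4$.
\begin{itemize}
\item A \emph{word} $y$ assigns to each box $v$ a polynomial $y_v$ with all individual degrees less than $d$.
\item A \emph{flux} $a$ assigns such a bivariate polynomial to each plane.
\item The flux $\delta y$ assigns to each plane the sum of the restrictions of $y$ from its two boxes. We call $y$ a \emph{codeword} if $\delta y=0$.
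\item A flux is \emph{flat} at a line if its four restrictions to that line sum to zero. Every $\delta y$ is flat at all lines.
\end{itemize}
We write $|y|$ and $|a|$ for the numbers of nonzero boxes and planes. The polynomials may be vector-valued, which changes nothing in Section~\ref{sec:greedy}.

Map the point $(t_1,t_2,t_3)$ of the box $(h,\omega)$ to $z=h+g(t_1)+g(t_2)+g(t_3)\in\bF^r$. By the definition of $\sigma$, glued points have the same image. Also $2\sum_j\deg g_j=r^2\ell<q/4$. Hence every polynomial $F(z)$ of individual degree at most $2$ pulls back to a codeword. Its value at the origin of the box $(h,0)$ is $F(h)$.

\subsection{Greedy Decoding}\label{sec:greedy}
Let $T$ be the random walk operator on boxes. By Fact~\ref{fact:weil}, its eigenvalues at characters that are nontrivial on $\bF_2^r$ are at most $2r/\ell\le10^{-3}$ in absolute value. Split a function $f$ into its average over $h$ and the remainder, and bound the average by Cauchy--Schwarz. This gives
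\begin{equation}\label{eq:walk}
\|Tf\|\le\big(\sqrt{|\supp f|/2^r}+10^{-3}\big)\|f\|.
\end{equation}
Call a box $v$ \emph{reducible} for $a$ if $|a+\delta w|<|a|$ for some word $w$ supported on $v$.

\begin{lemma}\label{lem:greedy}
The following hold in $X_r$.
\begin{enumerate}
\item Every nonzero codeword $y$ has $|y|\ge2^m/16$.
\item Let $|a|\le2^m/q$. If $\cB$ contains every reducible box and every box with a line where $a$ is not flat, then $|a|\le18q^2|\cB|$.
\item If $a$ is flat everywhere and $|a|\le2^m/q$, then $a=\delta y$ for some $y$ with $|y|\le|a|$.
\end{enumerate}
\end{lemma}
\begin{proof}
1. A nonzero polynomial on a box vanishes identically on fewer than $d\le q/2$ planes in each direction. So the indicator $f$ of the nonzero boxes satisfies $f\le2Tf$, and \eqref{eq:walk} gives the bound.

2. Let $f(v)$ count the nonzero planes of $v$, and fix $v\notin\cB$. Say that two planes $P,P'$ of $v$ in different directions \emph{conflict} if $a_P\ne a_{P'}$ on their common line. By flatness, one of the other two planes through that line is then nonzero. That plane belongs to the neighbor across $P$ or across $P'$. In the first case it determines $P'$ given $P$, and symmetrically in the second. So there are at most $3q\,(Tf)(v)$ conflicts.

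Call a plane \emph{heavy} if it has more than $q/4$ conflicts, and \emph{light} otherwise. The number $k$ of heavy planes is at most $24(Tf)(v)$. Conflicting planes differ at more than $q/2$ points of their line, and the third plane through each such point conflicts with one of them. Hence two light planes never conflict.

Suppose $k\le q/2$, so that each direction has at least $d$ light planes. Interpolate a polynomial $w$ on $v$ from $d$ light planes in direction $1$. It agrees with each light plane in directions $2$ and $3$ on $d$ parallel lines, and hence on the whole plane. For the same reason it then agrees with all light planes in direction $1$. So $a+\delta w$ has at most $k$ nonzero planes at $v$. As $v$ is not reducible, $f(v)\le k$. If instead $k>q/2$, then $f(v)\le3q<6k$.

We conclude that $f\le144\,Tf+3q\mathbf 1_\cB$ everywhere. Since $|\supp f|\le2|a|$, \eqref{eq:walk} gives $\|Tf\|\le\|f\|/500$. Therefore $\|f\|\le6q\sqrt{|\cB|}$, and $2|a|=\sum_vf(v)\le\|f\|^2\le36q^2|\cB|$.

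3. By item 2, a nonzero such $a$ has a reducible box. Reduce it and repeat.
\end{proof}

\subsection{Sign Gadget}
For a scalar word $y$ on $X_m$, let $\theta(y)=\sum_h\Tr y_{(h,0)}(0)\in\bF_2$.

\begin{lemma}\label{lem:sign}
For every set $\cB$ of fewer than $2^m/q^3$ boxes of $X_m$, some codeword $y$ vanishes on $\cB$ and has $\theta(y)=1$.
\end{lemma}
\begin{proof}
The boxes in $\cB$ contain fewer than $2^m$ points, so some nonzero multilinear $F$ vanishes at all their images. Choose $h_0\in\bF_2^m$ with $F(h_0)\ne0$, and $\alpha\in\bF$ with $\Tr(\alpha F(h_0))=1$. Let $I$ be the multilinear indicator of $h_0$ on $\bF_2^m$. The pullback of $\alpha FI$ is the required codeword.
\end{proof}

\subsection{Link Gadget}
Fix distinct $h_1,\dots,h_n\in\bF_2^m$. The \emph{value} of a scalar codeword $A$ on $X_m$ is $\val(A)=(\Tr A_{(h_i,0)}(0))_{i=1}^n$. By multilinear interpolation, every string is the value of some codeword. Two codewords are \emph{linked} if their values are equal or one is the image of the other under $\nxt$.

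\begin{lemma}\label{lem:link}
There are $r=m+O(\log m)$ and a list of $2^m\poly(m)$ \emph{link equations} on triples $(A,B,\Pi)$, where $A,B$ are scalar words on $X_m$ and $\Pi$ is a word on $X_r$ with $O(m^2)$ components, such that:
\begin{enumerate}
\item If $A,B$ are linked codewords, then some codeword $\Pi$ makes all the equations hold.
\item If codewords $A,B,\Pi$ fail fewer than $2^m/16$ equations, then they fail none, and $A,B$ are linked.
\end{enumerate}
Each equation is a circuit of size $\poly(m)$, each box is read by $\poly(m)$ equations, and the list can be constructed in time $\poly(2^m)$.
\end{lemma}
\begin{proof}
A NAND circuit of size $2^m\poly(m)$ reads the coefficient bits of two words and accepts exactly when they are linked codewords. Give each input and each gate a home slot in $\bF_2^r$, and give each gate two more slots for copies of its arguments. Let the permutation $\pi_0$ cycle through the slots of each wire. Let the permutations $\pi_1,\pi_2$ send the home slot of each gate to its two argument slots. Then $v:\bF_2^r\to\bF$ is an accepting transcript if and only if, pointwise,
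\[
v^2=v,\qquad v\circ\pi_0=v,\qquad
\mathbf 1_{\rm gates}\cdot(v+p+1)=0,\qquad \mathbf 1_{\rm output}\cdot(v+1)=0,
\]
where $p=(v\circ\pi_1)(v\circ\pi_2)$. By Fact~\ref{fact:benes}, each $v\circ\pi_i$ is obtained in $2r-1$ steps of the form
\[
v''(h)=v'(h)+s(h)\big(v'(h)+v'(h+e_j)\big)
\]
with $s$ known. Treat $p$ and the intermediate functions as further unknowns. We get $O(m)$ pointwise equations, each of degree at most $2$ in the unknown functions, their translates, and known functions.

Given a solution, replace every function by its multilinear extension. The difference of the two sides of each equation becomes a polynomial of individual degree at most $2$ that vanishes on $\bF_2^r$. By division it equals $\sum_j(z_j^2+z_j)R_j(z)$, where the $R_j$ have individual degree at most $2$. The intended $\Pi$ consists of the pullbacks of the extended unknowns and of all the $R_j$.

For each box of $X_r$, one link equation asserts all these polynomial identities on that box. It reads a translate by $e_j$ from the box $(h+e_j,\omega)$, and it has the pullbacks of the known polynomials built in. For each input bit, with home slot $h$, one more link equation compares that bit of $A$ or $B$ with the $v$-component of $\Pi_{(h,0)}(0)$. Item 1 follows.

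For item 2, translates of codewords are codewords, and products of two codewords are codewords with degree bound $q/2$. So the residuals of the identities form a codeword, which is zero by Lemma~\ref{lem:greedy}(1). At the origin of the box $(h,0)$ we have $z=h$, so every $z_j^2+z_j$ vanishes. The values of $\Pi$ at these origins therefore give an accepting transcript, whose input is a pair of linked codewords $A',B'$. These differ from $A,B$ on fewer than $2^m/16$ boxes, so $A'=A$ and $B'=B$.
\end{proof}

\section{The Fault-Tolerant Machine}\label{sec:machine}
We now combine the gadgets into a machine whose noise is measured by a global cost.

\subsection{Modes, Moves, and Cost}
The machine has four registers: the words $A,B,\Pi$ of Lemma~\ref{lem:link}, and a scalar flux $a$ on $X_m$. The \emph{defects} of these registers are the nonzero planes of $\delta A$, $\delta B$, $\delta\Pi$, and $a$, respectively. There are four \emph{modes}:
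\begin{center}
\begin{tabular}{lll}
Mode & Registers & Equations\\\hline
$\mA$ (hold $A$) & $A,a$ & none\\
$\mB$ (hold $B$) & $B,a$ & none\\
$\mL$ (link) & $A,B,\Pi,a$ & the link equations\\
$\mR$ (reject) & $A$ & $A_v=0$ for each box $v$
\end{tabular}
\end{center}
Two modes are \emph{compatible} if they share $A$ or $B$. The incompatible pairs are thus $\{\mA,\mB\}$ and $\{\mR,\mB\}$. A \emph{solution} of a mode assigns codewords to its word registers so that all its equations hold.

Let $W=\poly(m)$ exceed the number of equations that read any one box. The \emph{tests} of a mode are its equations, together with $W$ copies of ``this plane is not a defect'' for each plane of each of its registers. Label the tests of all modes by distinct elements of $V=\bF_2^\mu$, with $\mu$ minimal. We also call the elements of $V$ \emph{sites}.

A \emph{configuration} consists of the contents of the registers and a mode for each site. A \emph{move} does one of the following:
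\begin{itemize}
\item It changes the mode of one site.
\item It adds to $A$, $B$, or $\Pi$ a word supported on one box.
\item It adds $\delta w$ to $a$, where $w$ is supported on one box. We call this a \emph{flux move}.
\end{itemize}
The \emph{location} of the move is the site, or the register together with the box. There are at most $2|V|$ locations.

Let $Q=\poly(m)$ be an upper bound on $18q^2$, $W$, $|V|/2^m$, the number of tests affected by one location, and the number of locations affecting one test. Set
\[
\beta=\frac1{10^3Q^2},\qquad\gamma=\frac\beta{200Q},\qquad\xi=\frac\gamma{10^5Q^3}.
\]
In particular $10\beta|V|\le2^m/(100q)$. Let $G$ be an expander on $V$ of bias $\xi^2$ and degree $D=\poly(m)$, with $\beta D\ge\mu^3$. Put $\eta=\xi/D$.

For a site $u$ in mode $j$, let $E_u$ be the number of $G$-neighbors of $u$ that label a failed test of mode $j$, plus the number whose mode is incompatible with $j$. Let $E=\sum_uE_u$. The \emph{cost} of the configuration is $\cE=E/(D|V|)$. One move changes $E$ by at most $QD$.

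Let $p_j$ be the density in $V$ of the sites in mode $j$, let $\nu_j$ be the density of the failed tests of mode $j$, and let $\kappa_j$ be the density of the sites incompatible with $j$. Put $c_j=\nu_j+\kappa_j$ and $\bar c=\sum_jp_jc_j$. By \eqref{eq:mix},
\begin{equation}\label{eq:mean}
|\cE-\bar c|\le8\xi^2\le\xi.
\end{equation}

\begin{lemma}\label{lem:decode}
Suppose $\nu_j\le10\beta$, and let the registers of mode $j$ have $k$ defects in total. Then its words can be turned into a solution by changing at most $k$ boxes, and $Wk\le\nu_j|V|\le2Wk$.
\end{lemma}
\begin{proof}
The defects account for exactly $Wk$ failed tests. By Lemma~\ref{lem:greedy}(3), changing at most $k$ boxes turns the words into codewords. These fail at most $\nu_j|V|+Wk<2^m/16$ equations. By Lemma~\ref{lem:link} for $\mL$, and Lemma~\ref{lem:greedy}(1) for $\mR$, they fail none. So the original words fail at most $Wk$ equations.
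\end{proof}

\subsection{Safety}
\begin{lemma}\label{lem:safe}
Each configuration of cost at most $\beta$ can be assigned a component so that:
\begin{enumerate}
\item A move between two such configurations preserves the component.
\item If the component does not contain $0^n$, then $|a|\le10\beta|V|$.
\item Every component is assigned to some configuration with cost $0$ and $a=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call mode $j$ \emph{major} if $p_j\ge1/5$. Since $\bar c\le2\beta$, a major mode has $c_j\le10\beta$. So major modes are pairwise compatible, and by Lemma~\ref{lem:decode} the words of each are within $10\beta|V|$ boxes of a solution. By Lemma~\ref{lem:greedy}(1), a word is within $10\beta|V|+1$ boxes of at most one codeword. The decoded values of $A$ and $B$ in a major mode, whichever are present, lie in one component. Compatible modes share one of these registers, so all major modes give the same component. We assign that component.

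A mode with $p_j\ge1/4$ is still major after one move and has the same decoded codewords, which proves item 1. If the component avoids $0^n$, then $\mR$ is not major. Some other mode is, and it tests $a$, which proves item 2. For item 3, put all sites in mode $\mA$, let $A$ be a codeword with a value in the component, and let $a=0$.
\end{proof}

\subsection{Progress}
The next definition describes the freedom that will remain after some terms are violated.

\begin{definition}\label{def:mobile}
A nonempty set $\cL$ of configurations is \emph{mobile} if each member has cost at most $2\beta$ and has a set of \emph{available} locations, omitting at most $\eta|V|$, such that:
\begin{enumerate}
\item The flux $a$ is flat at all lines of each box whose flux location is available.
\item A move at an available location stays in $\cL$ if it strictly lowers the cost.
\item If the member has cost at most $\beta/2$, every move at an available location stays in $\cL$.
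\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:descent}
Every mobile set has a member of cost less than $\gamma$.
\end{lemma}
\begin{proof}
Take a member of least cost, and suppose its cost is at least $\gamma$. Then $\gamma/2\le\bar c\le3\beta$. Call $u\in V$ \emph{typical} if, for each mode $j$, the fractions of its neighbors that are in mode $j$ and that label failed tests of $j$ are within $\xi$ of $p_j$ and $\nu_j$, respectively. By \eqref{eq:mix}, at most $8\xi^2|V|\le\xi|V|$ vertices are atypical.

Call mode $j$ \emph{cheap} if $c_j<3\bar c$. Some mode $i$ has $c_i\le\bar c$. Moving a typical site from a mode $j$ that is not cheap to mode $i$ changes $E$ by at most
\[
D\big((\nu_i+2\kappa_i)-(\nu_j+2\kappa_j)+10\xi\big)\le D(10\xi-\bar c)<0.
\]
By minimality no such site is available. So every mode that is not cheap has $p_j\le2\xi$.

If two incompatible modes are both cheap, each has density at most $3\bar c$. Hence
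\[
\sum_jp_j\kappa_j=2p_\mB(p_\mA+p_\mR)\le36\bar c^2+8\xi.
\]
The modes that are not cheap contribute at most $8\xi$ to $\sum_jp_j\nu_j$. Since $36\bar c^2+16\xi\le\bar c/2$, some cheap mode $j$ has $p_j\nu_j\ge\bar c/8$. Thus $p_j,\nu_j\ge\gamma/16$ and $\nu_j\le9\beta$.

By Lemma~\ref{lem:decode}, some register of mode $j$ has between $\gamma|V|/(128Q)$ and $2^m/q$ defects. Let $\cB$ consist of its boxes whose locations are unavailable or affect a test with an atypical label. Then $|\cB|\le2Q\xi|V|$, so $18q^2|\cB|<\gamma|V|/(128Q)$. By Lemma~\ref{lem:greedy}(2), some box outside $\cB$ is reducible.

Reduce that box. In every mode containing this register, the number of failed plane tests drops by at least $W$ and fewer than $W$ equations change. The tests of other modes are unaffected. At most $Q$ tests change, all with typical labels, so $E$ changes by at most $D(Q\xi-p_j)<0$. This contradicts minimality.
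\end{proof}

\begin{lemma}\label{lem:progress}
If every string reaches $0^n$, then every mobile set has a member with at most $\eta|V|$ sites outside mode $\mR$.
\end{lemma}
\begin{proof}
As long as the cost stays at most $\beta/2$, we can rewrite sites or words toward any target until at most $\eta|V|$ locations differ from it. Indeed, until then one of the differing locations is available.

Say that a member is \emph{settled} at a solution of mode $j$ if at most $\eta|V|$ sites are outside mode $j$, each word of mode $j$ is within $8\gamma|V|$ boxes of the solution, and $|a|\le8\gamma|V|$ unless $j=\mR$. The last two conditions imply $\nu_j\le32Q\gamma$.

Start from the member given by Lemma~\ref{lem:descent}, which has $\bar c\le2\gamma$. Some mode $j$ has $p_j\ge1/4$, and hence $c_j\le8\gamma$. Switch the other sites to mode $j$. All $\nu_i$ stay fixed and all $p_i$ with $i\ne j$ only decrease. So $\bar c$ never exceeds $2\gamma+2\cdot8\gamma$, and the cost stays below $\beta/2$. By Lemma~\ref{lem:decode} we reach a settled member.

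Now suppose we are settled in a mode $j\ne\mR$. Let $j'$ be a compatible mode, with a solution that agrees with the current one on shared registers. First rewrite the words of $j'$ that do not belong to $j$. Then switch the sites to $j'$. Call a site \emph{stray} if it is outside $j$ during the first phase, or outside both $j$ and $j'$ during the second. There are at most $\eta|V|$ stray sites, and each accounts for at most $3D$ in $E$. The rest of $E$ comes from failed tests of $j$ and, in the second phase, of $j'$. So the cost is always at most $3\eta+64Q\gamma\le\beta/2$, and we become settled in mode $j'$.

In this way we can pass from $\mL$ to $\mA$, and from $\mB$ to $\mA$ through $\mL$ with $A=B$. From $\mA$ at a codeword $A$, we reach $\mA$ at any linked codeword $A'$ along
\[
\mA(A)\to\mL(A,A')\to\mB(A')\to\mL(A',A')\to\mA(A').
\]
Following $\nxt$, we reach a codeword of value $0^n$, then the zero codeword, and finally mode $\mR$.
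\end{proof}

\section{Enforcing the Cost Bound Locally}
This section turns the machine into a signed instance $\cP_0$ of complexity $\poly(m)$.

\subsection{The Instance}
Let $\Gamma$ be an expander on $V$ of bias $1/100$, with generators $\tau_1,\dots,\tau_\Delta$ and $\Delta=O(\mu^2)$. A \emph{square} is a cycle $u,\ u+\tau_i,\ u+\tau_i+\tau_j,\ u+\tau_j$ with $i\ne j$. Each vertex receives the budget $b=\beta D\ge1000\Delta$. Let $G'$ be an expander on $V$ of bias $\eta$ and degree $D'=\poly(m)$, with $D'\ge8QD$.

Give each location a root in $V$, using each root at most twice. The \emph{terminals} of a location are the $G'$-neighbors of its root and all $u$ for which computing $E_u$ reads something the location can change. The pairs (root, terminal) split into $\poly(m)$ partial permutations of $V$. The generators of $\Gamma$ contain a basis, so Fact~\ref{fact:benes} routes each of these along $\Gamma$. The \emph{road} of a location is the union of its paths. Each road is connected and has $\poly(m)$ vertices, and each vertex lies on $\poly(m)$ roads.

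Choose a power of two $M=\poly(m)$ that exceeds $200b$, $2D$, $3/\eta$, and the number of vertices of any road. Take it so large that any $b|V|/(M-1)^2$ edges meet at most $\eta|V|/3$ roads. Put $K=M^7$.

A \emph{flow} is an antisymmetric function $\varphi(u,u')$ on the edges of $\Gamma$. For a fixed orientation of each edge, its value lies in $K^{-2}\mathbb Z\cap[-M,M)$. We write $\|\varphi\|^2$ for the sum of $\varphi^2$ over unoriented edges. The \emph{slack} at $u$ is
\[
s_u=b-E_u-\sum_{u'\sim u}\big(K\varphi(u,u')+\varphi(u,u')^2\big).
\]
The linear terms cancel in pairs, so
\begin{equation}\label{eq:total}
\sum_us_u=b|V|-E-2\|\varphi\|^2.
\end{equation}

The basis strings of $\cP_0$ are pairs of a configuration and a flow, written in binary. There is a check $s_u\ge0$ for each $u\in V$, and a check that $a$ is flat for each line. There are also two kinds of \emph{transition terms}:
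\begin{enumerate}
\item For each location: make a move there, possibly a trivial one, and change $\varphi$ arbitrarily on its road.
\item For each square: change $\varphi$ arbitrarily on its four edges.
\end{enumerate}
The \emph{guards} of a transition term are the checks that read a bit it can change. The term imposes $\Psi(x)=\pm\Psi(x')$ whenever $x'$ arises from $x$ as described and both strings pass all the guards. The sign is $(-1)^{\theta(w)}$ for a flux move by $\delta w$, and $+1$ otherwise.

The instance has between $|V|$ and $|V|\poly(m)$ terms, has complexity $\poly(m)$, and can be constructed in time $\poly(2^m)$.

\subsection{Robustness}
Fix a state $\Psi\ne0$. A basis string is \emph{live} if its amplitude is nonzero, and a configuration is live if it is part of a live string. A transition term is \emph{broken} if $\Psi$ violates it or one of its guards. Live strings pass every check that $\Psi$ satisfies. An unbroken transition takes a live string to a live string whenever the result passes its guards.

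Each check guards $\poly(m)$ terms. So there is an $\epsilon=1/\poly(m)$ with the following property: if $\Psi$ violates at most $\epsilon|V|$ terms, then the violated checks, the broken terms, and the corners of broken squares number at most $|V|/K^3$ in total.

\begin{lemma}\label{lem:ledger}
If $\Psi\ne0$ violates at most $\epsilon|V|$ terms of $\cP_0$, then the live configurations form a mobile set.
\end{lemma}

We first prove two claims. The first moves slack to where it is needed.

\begin{claim}\label{claim:balance}
Let $U$ be a connected subgraph of $\Gamma$ with at most $M$ vertices, on whose edges $|\varphi|\le M-1$. Suppose $s_u\ge-M^2$ for all $u\in U$ and $\sum_{u\in U}s_u\ge1$. Then all slacks in $U$ can be made nonnegative by changing $\varphi$ by at most $3M^3/K$ on each edge of $U$.
\end{claim}
\begin{proof}
Ignore rounding and the quadratic terms at first. Transfers of total size at most $2M^3$ along a spanning tree leave every vertex with slack at least $1/M$. They change $\varphi$ by at most $2M^3/K$ on each edge. Rounding to multiples of $K^{-2}$ changes each slack by at most $\Delta/K$. The quadratic terms change it by at most $6\Delta M^4/K$. These errors sum to less than $1/M$.
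\end{proof}

Let $\dvg(u)=\sum_{u'\sim u}\varphi(u,u')$, and let the \emph{curl} of an oriented square be the sum of $\varphi$ around it.

\begin{claim}\label{claim:hodge}
$\sum_{\rm squares}\curl^2+\sum_u\dvg(u)^2\ge\frac23\Delta\|\varphi\|^2$.
\end{claim}
\begin{proof}
Put $\varphi_i(u)=\varphi(u,u+\tau_i)$, and use the unitary Fourier transform. For a character $\chi$, let $I_\chi=\{i:\chi(\tau_i)=-1\}$. By antisymmetry, $\hat\varphi_i(\chi)=0$ unless $i\in I_\chi$. The curl at $u$ in directions $i,j$ is
\[
\varphi_i(u)-\varphi_i(u+\tau_j)-\varphi_j(u)+\varphi_j(u+\tau_i).
\]
Its coefficient at $\chi$ is $2(\hat\varphi_i-\hat\varphi_j)$ if $i,j\in I_\chi$, and $0$ otherwise. Each square arises from four vertices $u$. So the left side of the claim equals
\[
\sum_\chi\Big[\sum_{i<j\in I_\chi}(\hat\varphi_i-\hat\varphi_j)^2+\Big(\sum_i\hat\varphi_i\Big)^2\Big]=\sum_\chi|I_\chi|\sum_i\hat\varphi_i^2.
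\]
Finally, $|I_\chi|\ge\Delta/3$ for nontrivial $\chi$, and $\sum_i\|\varphi_i\|^2=2\|\varphi\|^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ledger}]
The quantities $|s_u|$, $\dvg(u)^2$, and $\curl^2$ are always at most $K^2$. So violated checks, broken squares, and their corners contribute at most $|V|$ to each sum below. In particular, \eqref{eq:total} shows that every live string has
\begin{equation}\label{eq:live}
E+2\|\varphi\|^2\le2b|V|.
\end{equation}
Thus live configurations have cost at most $2\beta$. Fix one, and among its live strings choose one that minimizes $\|\varphi\|^2$.

\emph{Vertices.} Suppose $u$ is not a corner of a broken square. Then $s_u\ge0$. If $s_u>b$, some edge has $\varphi(u,u')<0$. Moving that value by $K^{-2}$ toward zero keeps all guards satisfied and lowers $\|\varphi\|^2$, a contradiction. So $0\le s_u\le b$. It follows that $K|\dvg(u)|\le b+2D+\Delta M^2$, and hence $|\dvg(u)|\le1$.

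\emph{Squares.} Orient each square so that its curl is nonnegative. Call it \emph{tight} if one of its oriented edges has $\varphi<-(M-2)$. Suppose a square is unbroken, is not tight, and has curl at least $3$. Subtract $1$ from $\varphi$ around it. This preserves all divergences, lowers $\|\varphi\|^2$ by at least $2$, and raises the total slack of its corners by at least $4$. Each corner loses at most $M^2$, and now $|\varphi|\le M-1$ on the square. Claim~\ref{claim:balance} restores the guards while raising $\|\varphi\|^2$ by less than $1$. The two changes together form one transition, contradicting minimality. So every unbroken square that is not tight has curl less than $3$.

\emph{Tight squares.} There are at most $\Delta\|\varphi\|^2/(M-2)^2$ of these. In a tight square, the very negative edge cancels the larger of its two adjacent edges up to an error of $2$. Hence $\curl\le4+m_1+m_2$, where $m_1,m_2$ are the minima of $|\varphi|$ over the two pairs of opposite edges.

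Let $\psi$ equal $|\varphi|$ on edges where $|\varphi|>\sqrt M$, and $0$ elsewhere. A tight square with opposite pairs $\{f_1,f_1'\}$ and $\{f_2,f_2'\}$ then has
\[
\curl^2\le48+6M+3\big(\psi(f_1)\psi(f_1')+\psi(f_2)\psi(f_2')\big).
\]
By \eqref{eq:live}, each function $\psi_i(u)=\psi(u,u+\tau_i)$ has support of density at most $2b/M\le1/100$. As $\Gamma$ has bias $1/100$, the sum of the opposite-edge products over all squares is at most
\[
\frac14\sum_{i,j}\sum_u\psi_i(u)\psi_i(u+\tau_j)\le\frac\Delta4\cdot\frac2{100}\sum_i\|\psi_i\|^2\le\frac\Delta{100}\|\varphi\|^2.
\]
So tight squares contribute at most $\Delta\|\varphi\|^2/6$ to $\sum\curl^2$. There are at most $\Delta^2|V|/8$ squares in all, and Claim~\ref{claim:hodge} gives
\[
\tfrac23\Delta\|\varphi\|^2\le\tfrac16\Delta\|\varphi\|^2+\tfrac98\Delta^2|V|+3|V|.
\]
Therefore $\|\varphi\|^2\le3\Delta|V|$.

\emph{Spare budget.} If the cost is at most $\beta/2$, then \eqref{eq:total} now gives $\sum_us_u\ge0.49\,b|V|$. Since $s_u\le b$ away from broken squares, at least a third of the vertices have $s_u\ge1$. By \eqref{eq:mix}, all but $144\eta^2|V|$ vertices have at least $D'/4\ge2QD$ such neighbors in $G'$.

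\emph{Available locations.} Declare a location available if:
\begin{itemize}
\item its term is unbroken;
\item $|\varphi|\le M-1$ on its road;
\item when the cost is at most $\beta/2$, its root has at least $2QD$ neighbors in $G'$ with slack at least $1$.
\end{itemize}
Each condition excludes at most $\eta|V|/3$ locations. For the second we use \eqref{eq:live} and the choice of $M$. Item 1 of Definition~\ref{def:mobile} holds because the flatness checks of a box guard its flux location.

All slacks on the road of an available location are nonnegative. Make a move there, and suppose that it strictly lowers the integer $E$ or that the cost was at most $\beta/2$. Only slacks on the road change. Afterwards each of them is at least $-2D$, and their sum is at least $1$. Claim~\ref{claim:balance} makes them all nonnegative, and moves preserve flatness. The resulting string passes all guards, so it is live. This proves items 2 and 3.
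\end{proof}

\section{Quantum Probabilistically Checkable Proofs}
\begin{theorem}\label{thm:main}
There are absolute constants $k,C$ such that every language $L\in\PSPACE$ has a deterministic polynomial-time reduction $x\mapsto\cP$ to signed instances of quantum $k$-SAT with the following properties:
\begin{enumerate}
\item (Completeness) If $x\in L$, then $\viol(\cP)=0$.
\item (Soundness) If $x\notin L$, then $\viol(\cP)\ge|\cP|/(\log|\cP|)^C$.
\end{enumerate}
\end{theorem}

Satisfiability of signed instances is in $\PSPACE$, since it asks for a string from which no negative cycle is reachable. So the gap problem is $\PSPACE$-complete. We first prove both properties for $\cP_0$, and then reduce its locality.

\subsection{Completeness and Soundness}
\begin{claim}\label{claim:complete}
If some string never reaches $0^n$, then $\cP_0$ is satisfiable.
\end{claim}
\begin{proof}
Fix a component that avoids $0^n$. By \eqref{eq:total}, a basis string that passes all checks has cost at most $\beta$. Let $\Omega$ be the set of such strings to which Lemma~\ref{lem:safe} assigns the fixed component. It is nonempty, by Lemma~\ref{lem:safe}(3) with the zero flow.

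Every string in $\Omega$ has a flat flux with $|a|\le10\beta|V|$. By Lemma~\ref{lem:greedy}, there is a unique word $y_a$ with $\delta y_a=a$ and $|y_a|\le10\beta|V|$. Let $\Psi$ equal $(-1)^{\theta(y_a)}$ on $\Omega$ and $0$ elsewhere. It satisfies all checks.

Suppose a transition term relates two strings. If one is in $\Omega$, then the other passes all checks, and it is in $\Omega$ by Lemma~\ref{lem:safe}(1). Only flux moves can change the amplitude within $\Omega$. If $a'=a+\delta w$, then $y_a+w+y_{a'}$ is a codeword on fewer than $2^m/16$ boxes, so it is zero. The two amplitudes therefore differ by $(-1)^{\theta(w)}$, as required.
\end{proof}

\begin{claim}\label{claim:sound}
If every string reaches $0^n$, then $\viol(\cP_0)>\epsilon|V|$.
\end{claim}
\begin{proof}
Suppose $\Psi\ne0$ violates at most $\epsilon|V|$ terms. By Lemmas~\ref{lem:ledger} and~\ref{lem:progress}, some live string $x$ has at most $\eta|V|$ sites outside mode $\mR$. Let $\cB$ contain each box of $X_m$ whose flux term is broken. Let it also contain each box whose flux moves affect a test that is $G$-adjacent to one of those sites. Each test on $a$ involves two boxes, so
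\[
|\cB|\le|V|/K^3+2\eta D|V|\le3\xi Q2^m<2^m/q^3.
\]
Mode $\mR$ does not test $a$. Hence a flux move outside $\cB$ changes no $E_u$, and we can make it without changing the flow.

Take the codeword $y$ of Lemma~\ref{lem:sign}, and apply the flux moves given by its nonzero boxes one at a time. Their total effect is $\delta y=0$, so we return to $x$. Their signs multiply to $(-1)^{\theta(y)}=-1$. Thus $\Psi(x)=-\Psi(x)$, although $x$ is live.
\end{proof}

\subsection{Locality Reduction}
\begin{lemma}\label{lem:local}
From a signed instance $\cP_0$ of complexity $t$, one can construct in polynomial time a signed instance $\cP$ of constant locality with $|\cP_0|\le|\cP|\le|\cP_0|\poly(t)$. If $\cP_0$ is satisfiable then so is $\cP$, and in all cases $\viol(\cP_0)\le t^2\viol(\cP)$.
\end{lemma}
\begin{proof}
Add all trivial triples $(x,x,+)$ to each term, and call the original bits \emph{data}. Give each data bit a unary \emph{pointer} ranging over the terms that contain it. Give each term a \emph{gadget}, consisting of a unary clock, ancillas, and a register holding a mask $d$ and a sign. The steps of the clock do the following, in order:
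\begin{enumerate}
\item Lock the term's data bits $x$, one at a time.
\item Compute reversibly, one gate at a time, whether $(x,x+d,\text{sign})$ is in the term.
\item Pass a \emph{turnstile}, which is open only if the output bit is $1$.
\item Undo the computation in step 2.
\item Add $d$ to $x$ bit by bit, and apply the sign.
\item Unlock the data bits, one at a time.
\end{enumerate}
Each step is a signed term equating the amplitudes before and after it. A bit can be locked or unlocked only while its pointer points to this gadget. The gadget \emph{holds} the bit between these two steps, and is \emph{idle} at either end of its clock.

Further terms let an idle gadget flip each bit of its mask and sign. Others let a pointer move between two consecutive gadgets when neither holds its bit. Checks require that unary strings are well formed, that a held bit points to its holder, and that the ancillas of an idle gadget are zero. Every one of these terms acts on $O(1)$ bits.

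To \emph{retract} a gadget, run it backward to the idle position if it is before the turnstile, and forward otherwise.

Suppose $\Psi$ satisfies $\cP_0$. Given a string that passes the unary and holding checks, retract all gadgets. They hold disjoint bits, so the order does not matter. If all ancillas end at zero, give the string the amplitude of the resulting data under $\Psi$, times the signs met. Give all other strings amplitude zero. Every term except the turnstiles holds by construction. The two sides of an open turnstile retract to the same ancilla values. If these are zero, the computed output is correct, so the required equality follows from the original term. Otherwise both amplitudes vanish.

Conversely, let a nonzero state of $\cP$ be given. Call a gadget or pointer \emph{damaged} if one of its terms is violated, where holding checks belong to gadgets. Start from a string of nonzero amplitude and retract all undamaged gadgets. This keeps the amplitude nonzero. Fixing all non-data bits at the resulting values gives a nonzero state $\Psi$ of the data.

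Consider a term of $\cP_0$ such that the pointers of all its bits, and all gadgets that use those bits, are undamaged. For any triple in this term, we can move the pointers, load the triple, and run the gadget from the start of its clock to the end. Using trivial triples to return the clock, we can then restore all non-data bits. So $\Psi$ satisfies the term. Each damaged gadget or pointer excludes at most $t^2$ terms of $\cP_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Reduce $x$ to a circuit $\nxt$ by Lemma~\ref{lem:hard}, construct $\cP_0$, and apply Lemma~\ref{lem:local} with $t=\poly(m)$. This takes time $\poly(2^m)=\poly(|x|)$, and $2^m\le|\cP|\le2^m\poly(m)$. If $x\in L$, then $\cP$ is satisfiable by Claim~\ref{claim:complete}. If $x\notin L$, then Claim~\ref{claim:sound} gives
\[
\viol(\cP)\ge\epsilon|V|/t^2\ge|\cP|/\poly(m)\ge|\cP|/(\log|\cP|)^C.\qedhere
\]
\end{proof}

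\begin{thebibliography}{ABGNV26}\small
\bibitem[AAV13]{AAV13} D.~Aharonov, I.~Arad, and T.~Vidick. The quantum PCP conjecture. \emph{SIGACT News}, 2013.
\bibitem[AB22]{AB22} A.~Anshu and N.~P.~Breuckmann. A construction of combinatorial NLTS. \emph{J. Math. Phys.}, 2022.
\bibitem[ABGNV26]{ABGNV26} A.~Anshu, N.~P.~Breuckmann, L.~Golowich, Q.~T.~Nguyen, and U.~Vazirani. Classical adversarial fault-tolerance and PCPs. \emph{FOCS}, 2026. arXiv:2608.16860.
\bibitem[ABN24]{ABN24} A.~Anshu, N.~P.~Breuckmann, and Q.~T.~Nguyen. Circuit-to-Hamiltonian from tensor networks and fault tolerance. \emph{STOC}, 2024.
\bibitem[AG19]{AG19} D.~Aharonov and A.~B.~Grilo. Stoquastic PCP vs.\ randomness. \emph{FOCS}, 2019.
\bibitem[ALMSS98]{ALMSS98} S.~Arora, C.~Lund, R.~Motwani, M.~Sudan, and M.~Szegedy. Proof verification and the hardness of approximation problems. \emph{J. ACM}, 1998.
\bibitem[AN02]{AN02} D.~Aharonov and T.~Naveh. Quantum NP: a survey. arXiv:quant-ph/0210077.
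\bibitem[AS98]{AS98} S.~Arora and S.~Safra. Probabilistic checking of proofs: a new characterization of NP. \emph{J. ACM}, 1998.
\bibitem[Ben65]{Ben65} V.~E.~Bene\v{s}. \emph{Mathematical Theory of Connecting Networks and Telephone Traffic}. Academic Press, 1965.
\bibitem[BGV26]{BGV26} N.~P.~Breuckmann, L.~Golowich, and U.~Vazirani. Fault-tolerant quantum computation with adversarial errors. arXiv:2608.16857.
\bibitem[BNZ26]{BNZ26} M.~Bafna, Q.~T.~Nguyen, and T.~Zhang. Gap amplification for local Hamiltonians with combinatorial soundness. arXiv:2610.04952.
\bibitem[Bra06]{Bra06} S.~Bravyi. Efficient algorithm for a quantum analogue of 2-SAT. arXiv:quant-ph/0602108.
\bibitem[BS06]{BS06} E.~Ben-Sasson and M.~Sudan. Robust locally testable codes and products of codes. \emph{Random Struct. Algorithms}, 2006.
\bibitem[BS08]{BS08} E.~Ben-Sasson and M.~Sudan. Short PCPs with polylog query complexity. \emph{SIAM J. Comput.}, 2008.
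\bibitem[DELLM22]{DELLM22} I.~Dinur, S.~Evra, R.~Livne, A.~Lubotzky, and S.~Mozes. Locally testable codes with constant rate, distance, and locality. \emph{STOC}, 2022.
\bibitem[DLV24]{DLV24} I.~Dinur, T.-C.~Lin, and T.~Vidick. Expansion of high-dimensional cubical complexes with application to quantum locally testable codes. \emph{FOCS}, 2024.
\bibitem[DLZ23]{DLZ23} I.~Dinur, S.~Liu, and R.~Y.~Zhang. New codes on high dimensional expanders. Preprint, 2023.
\bibitem[FL18]{FL18} B.~Fefferman and C.~Y.-Y.~Lin. A complete characterization of unitary quantum space. \emph{ITCS}, 2018.
\bibitem[GJ26]{GJ26} W.~Gay and F.~G.~Jeronimo. Constant-query PCPs of length $O(n\log n)$ for Circuit-SAT via code-to-PCP holography. arXiv:2611.37771.
\bibitem[HO24]{HO24} S.~Hirahara and N.~Ohsaka. Probabilistically checkable reconfiguration proofs and inapproximability of reconfiguration problems. \emph{STOC}, 2024.
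\bibitem[KM23]{KM23} Karthik C.~S. and P.~Manurangsi. On inapproximability of reconfiguration problems: PSPACE-hardness and some tight NP-hardness results. Preprint, 2023.
\bibitem[KSV02]{KSV02} A.~Kitaev, A.~Shen, and M.~Vyalyi. \emph{Classical and Quantum Computation}. AMS, 2002.
\bibitem[KT26]{KT26} S.~Kopparty and I.~Tamo. Algebraic expander codes. arXiv:2603.24788.
\bibitem[LN97]{LN97} R.~Lidl and H.~Niederreiter. \emph{Finite Fields}. Cambridge University Press, 1997.
\bibitem[PK22]{PK22} P.~Panteleev and G.~Kalachev. Asymptotically good quantum and locally testable classical LDPC codes. \emph{STOC}, 2022.
\bibitem[PS94]{PS94} A.~Polishchuk and D.~A.~Spielman. Nearly-linear size holographic proofs. \emph{STOC}, 1994.
\bibitem[Vid15]{Vid15} M.~Viderman. A combination of testability and decodability by tensor products. \emph{Random Struct. Algorithms}, 2015.
\end{thebibliography}

\end{document}
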